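# Approximation of convex bodies by polytopes and the density of sphere packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C\subset\mathbb R^d$ be a convex body with barycenter at the origin. We show that, in the worst case, the least number of vertices of a polytope $P$ with $P\subset C\subset(1+\epsilon)P$ is $\Delta_d\bigl((2+o(1))/\epsilon\bigr)^{(d-1)/2}$. Here $\Delta_d$ is the maximal density of a sphere packing in $\mathbb R^d$, and $o(1)\to0$ as $d\to\infty$ and $\epsilon\to0$ at arbitrary rates. The same formula holds for symmetric bodies. In particular, $O\bigl((0.94/\sqrt\epsilon)^{d-1}\bigr)$ vertices suffice whenever $\epsilon$ is below an absolute constant. We also strengthen Barvinok's theorem on thrifty approximations so that it gives exponentially fewer vertices for every fixed approximation factor.

## 1. Introduction and main results

For a convex body $C\subset\mathbb R^d$ with the origin in its interior and a number $\tau>1$, let $v(C,\tau)$ be the least number of vertices of a polytope $P$ satisfying
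$$P\subset C\subset\tau P.$$
We want to know how large $v(C,\tau)$ can be for given $d$ and $\tau$. We call $C$ *symmetric* if $C=-C$ and *centered* if its barycenter is the origin.

Our first result answers the question for $\tau$ near $1$, up to a factor of $(1+o(1))^d$. Let $\Delta_d$ be the maximal density of a packing of congruent Euclidean balls in $\mathbb R^d$.

**(1.1) Theorem.**

1. *For every $\gamma>\sqrt2$ there are $\epsilon_0=\epsilon_0(\gamma)>0$ and $A=A(\gamma)$ such that*
$$v(C,1+\epsilon)\ \le\ A\,\Delta_d\left(\frac{\gamma}{\sqrt\epsilon}\right)^{d-1}$$
*for all $d\ge2$, all $0<\epsilon<\epsilon_0$ and all centered convex bodies $C\subset\mathbb R^d$.*

2. *For every $d\ge2$ and $0<\epsilon<1/2$ there is a symmetric convex body $C\subset\mathbb R^d$ with*
$$v(C,1+\epsilon)\ \ge\ \frac{\Delta_d}{e\sqrt d\,(d+1)}\left(\frac{\sqrt{2-2\epsilon}}{\sqrt\epsilon}\right)^{d-1}.$$

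If $C$ is symmetric, doubling $A$ lets us take the polytope in Part 1 symmetric.

Barvinok [Ba14] obtained the bound $\bigl(\gamma\epsilon^{-1/2}\ln(1/\epsilon)\bigr)^d$ for symmetric bodies, for any $\gamma>e/(4\sqrt2)$ and small $\epsilon$. Naszódi, Nazarov and Ryabogin [NNR20] removed the logarithm and the symmetry assumption. They proved the bound $e^{O(d)}\epsilon^{-(d-1)/2}$ for centered bodies and $\epsilon<1/2$; see [AFM24] for another approach. To our knowledge this was the best estimate uniform in $C$ and $d$. Theorem 1.1 identifies the unspecified factor $e^{O(d)}$ in it.

The inequality $\Delta_d\le2^{-(0.599+o(1))d}$ of Kabatiansky and Levenshtein [KL78] gives a numerical version, since $\sqrt2\cdot2^{-0.599}<0.94$.

**(1.2) Corollary.** *There are absolute constants $A,\epsilon_0>0$ such that*
$$v(C,1+\epsilon)\ \le\ A\left(\frac{0.94}{\sqrt\epsilon}\right)^{d-1}$$
*for all $d\ge2$, all $0<\epsilon<\epsilon_0$ and all centered convex bodies $C\subset\mathbb R^d$.*

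Thus the coefficient of $\epsilon^{-(d-1)/2}$ decays exponentially with the dimension. By Theorem 1.1, finding the best constant in place of $0.94$ is equivalent to finding $\limsup\Delta_d^{1/d}$. The Euclidean ball requires $\bigl((1+o(1))/\sqrt{2\epsilon}\bigr)^{d-1}$ vertices, by Rogers' bound for coverings of the sphere [Ro63]. Hence the ball is the hardest body to approximate, up to a factor of $(1+o(1))^d$, if and only if $\Delta_d^{1/d}\to1/2$.

The number $\epsilon_0$ produced by our proof is very small. Our second result has an independent proof, is explicit, and applies to every $\tau$.

**(1.3) Theorem.** *Let $d\ge1$ and $1\le m\le k$ be integers, let $\tau,\mu\ge1$, and put $\lambda=(2\tau+\mu-1)/(\mu+1)$. Suppose that*
$$\left(\lambda-\sqrt{\lambda^2-1}\right)^m+\left(\lambda+\sqrt{\lambda^2-1}\right)^m\ \ge\ 6\binom{d+k}{d}^{1/2}\binom{d+k-m}{d}^{-1/2}.$$
*Then every convex body $C\subset\mathbb R^d$ with the origin in its interior and with $-C\subset\mu C$ satisfies*
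$$v(C,\tau)\ \le\ 8\binom{d+k}{d}.$$
*If $\mu=1$, the polytope can be taken symmetric.*

The case $m=k$ is exactly Theorems 1.1 and 1.4 of [Ba14]. For large $k$ it is better to take $m$ much smaller than $k$.

**(1.4) Corollary.** *For every $\gamma>1$ there is $k_0=k_0(\gamma)$ such that for all $k\ge k_0$, all $d$ and all symmetric convex bodies $C\subset\mathbb R^d$,*
$$v(C,\tau)\ \le\ 8\binom{d+k}{d}\qquad\text{for}\qquad\tau=\gamma\,\frac{d+2k}{2\sqrt{k(d+k)}}.$$

For $d\gg k\gg1$ the factor $\tau$ is about $\frac12\sqrt{d/k}$. With the same number of vertices, [Ba14] gives $\frac{\sqrt e}2\sqrt{d/k}$. For fixed $\tau>1$ and $d\to\infty$, taking $k$ proportional to $d$ yields
$$\frac1d\ln v(C,\tau)\le(1+a)\ln(1+a)-a\ln a+o(1),\quad\text{where}\quad 2\ln\left(\tau+\sqrt{\tau^2-1}\right)=\ln\left(1+\frac1a\right).$$
This is the expression obtained in [KL78] for spherical codes of angle $\arccos(1/\tau)$. The bound of [Ba14] has the same form, but with the extra term $a^{-1}\ln(1+a)$ on the right of the equation for $a$. Our bound is therefore exponentially smaller for each $\tau>1$, and the ratio of the two exponents tends to $1/e$ as $\tau\to\infty$.

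We do not improve the order $\tau^{-2}\ln\tau$ of this exponent for large $\tau$, which was recently derived in another way by Milo [Mi26]. In this range centered bodies can need many more vertices than symmetric ones, as Huang and Rudelson have shown [HR26].

Section 2 contains the tools: a bound for finite packings, inequalities for entropy and for Gaussian vectors, regular ellipsoids, and sparsification. Section 3 contains the proofs. For Theorem 1.1 we reduce the problem to a packing problem on the graph of a Lipschitz map, with an indefinite metric. We then find a scale at which the map is nearly affine, so that the packing becomes a Euclidean one. For Theorem 1.3 we follow [Ba14], but replace the minimum volume ellipsoid by a near-maximizer of a ratio of powers of two determinants.

## 2. Preliminaries

We write $\|\cdot\|$ for the Euclidean norm, $B\subset\mathbb R^d$ for the unit ball and $C^\circ$ for the polar of $C$. **Volume is normalized so that $\operatorname{vol}B=1$**, and densities are taken with respect to this volume. A set is *$\delta$-separated* if its distinct points are at distance at least $\delta$. We use the trivial bounds $2^{-d}\le\Delta_d\le1$.

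### (2.1) Finite packings

The next lemma uses an exchange argument known for independent sets in vertex-transitive graphs, cf. [Zh11].

**(2.1.1) Lemma.** *A finite $\delta$-separated set $\Lambda\subset\mathbb R^d$ satisfies*
$$|\Lambda|\le\Delta_d(2/\delta)^d\operatorname{vol}(\Lambda+\delta B).$$

*Proof.* Embed $\Lambda+\delta B$ isometrically in a large flat torus $\mathbb T$, and let $\Pi\subset\mathbb T$ be a $\delta$-separated set of the largest cardinality. It lifts to a periodic packing, so $|\Pi|/\operatorname{vol}\mathbb T\le\Delta_d(2/\delta)^d$.

For $a\in\mathbb T$, delete from $\Pi$ the points lying in $a+\Lambda+\delta B$ and insert $a+\Lambda$. The new set is $\delta$-separated, so $|\Lambda|\le|\Pi\cap(a+\Lambda+\delta B)|$. Averaging over $a$ finishes the proof. ∎

### (2.2) Entropy

Let $H$ denote Shannon entropy and $h$ differential entropy. Gibbs' inequality states that $h(Y)\le\mathbf E\,\psi(Y)+\ln\int e^{-\psi}$. The same holds for $H$, with a sum in place of the integral. Put
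$$c_d=\ln\frac{d!\,e^d}{d^d},\qquad\text{so that}\qquad c_d\le\ln\bigl(e\sqrt d\bigr)\le d.$$

**(2.2.1) Lemma.**

1. *Let $K\subset\mathbb R^d$ be a convex body containing a ball of radius $r$, and let $Y$ be a random vector with finite mean and finite differential entropy. Then*
$$h(Y)\le\ln\operatorname{vol}K+c_d+\frac dr\,\mathbf E\operatorname{dist}(Y,K).$$

2. *Let $G\succeq\kappa I$ be a symmetric matrix, where $\kappa>0$. Let $Y$ take finitely many values, any two distinct ones satisfying $\langle G(y-y'),y-y'\rangle\ge\delta^2$. Then for all $w\in\mathbb R^d$ and $\sigma>0$,*
$$H(Y)\le\ln\left(\Delta_d\Bigl(\frac{2\sigma}\delta\Bigr)^d\right)+\frac12\ln\det G+c_d+\frac d\sigma\left(\mathbf E\|Y-w\|+\frac\delta{\sqrt\kappa}-\sigma\right).$$

*Proof.* In Part 1 we may assume that $rB\subset K$. The gauge of $K$ then satisfies $\|y\|_K\le1+\operatorname{dist}(y,K)/r$. Apply Gibbs' inequality with $\psi(y)=d\|y\|_K$, for which $\int e^{-\psi}=d!\,d^{-d}\operatorname{vol}K$.

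In Part 2, put $\delta'=\delta/\sqrt\kappa$ and $b=\Delta_d(2/\delta)^d\sqrt{\det G}$. Let $\Lambda_s$ be the set of values of $Y$ in $w+sB$. The set $G^{1/2}\Lambda_s$ is $\delta$-separated, and its $\delta$-neighborhood lies in $G^{1/2}\bigl(w+(s+\delta')B\bigr)$. By Lemma 2.1.1, $|\Lambda_s|\le b(s+\delta')^d$. Summing over the values of $Y$, we get for $t>0$
$$\sum_ye^{-t\|y-w\|}=\int_0^\infty te^{-ts}|\Lambda_s|\,ds\le b\,e^{t\delta'}\,d!\,t^{-d}.$$
Apply Gibbs' inequality with $\psi(y)=t\|y-w\|$ and $t=d/\sigma$. ∎

### (2.3) Gaussian vectors

Throughout, $g$ is a Gaussian vector in $\mathbb R^d$ with mean $0$ and covariance $I/d$, independent of the other random vectors in use. Thus $\mathbf E\|g\|^2=1$. Gaussians maximize entropy under a bound on the second moment, so comparison with the uniform distribution on $\sigma B$ gives
$$h(\sigma g)\ge d\ln\sigma.\tag{2.3.1}$$
For a $d\times d$ matrix $J$ we put $\|J\|_2^2=\mathbf E\|Jg\|^2=\operatorname{tr}(J^*J)/d$. Note that $\|J\|_2$ is at most the operator norm of $J$. For a smooth Lipschitz map $\phi:\mathbb R^d\to\mathbb R^d$ with $\mathbf E\,\phi(g)=0$, the Gaussian Poincaré inequality reads
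$$\mathbf E\|\phi(g)\|^2\le\mathbf E\|D\phi(g)\|_2^2.\tag{2.3.2}$$

**(2.3.3) Lemma.** *Let the law of $Y$ be a finite mixture of non-degenerate Gaussians. Let $W=Y+sg'$, where $s>0$ and $g'$ is a copy of $g$ independent of $Y$. Then $\alpha=\bigl(h(W)-h(Y)\bigr)/d$ is non-negative. If $\psi(y,w)$ is continuous, has at most linear growth, and is $1$-Lipschitz in $y$, then*
$$\bigl|\mathbf E\,\psi(Y,W)-\mathbf E\,\psi(W+sg,W)\bigr|\le s\sqrt{2\alpha}.$$

*Proof.* Let $p_Y$ and $p_W$ be the densities of $Y$ and $W$. The law of $Y$ given $W=w$ has density $p_Y(y)/p_W(w)$ with respect to the law of $w+sg$. Hence the relative entropy $\mathcal D(w)\ge0$ of the first law with respect to the second satisfies $\mathbf E\,\mathcal D(W)=d\alpha$.

By Talagrand's inequality [Ta96], the quadratic transportation distance between the two laws is at most $s\sqrt{2\mathcal D(w)/d}$. This also bounds the difference between the two integrals of $\psi(\cdot,w)$. Average over $w$ and use the concavity of the square root. ∎

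### (2.4) Regular ellipsoids

Let $N(K,K')$ be the least number of translates of $K'$ that cover $K$. The following result is due to Pisier [Pi89] for symmetric bodies and to Vritsiou [Vr24, Theorem 2, with $\beta=1/3$] in general.

**(2.4.1) Theorem.** *There is an absolute constant $c\ge1$ such that every centered convex body in $\mathbb R^d$ has an invertible linear image $C$ for which*
$$\max\bigl\{N(C,RB),\,N(C^\circ,RB),\,N(B,RC),\,N(B,RC^\circ)\bigr\}\le\exp\bigl(cdR^{-1/3}\bigr)\quad\text{for all }R\ge c^3.$$

We also need the Blaschke–Santaló inequality: $\operatorname{vol}C\cdot\operatorname{vol}C^\circ\le1$ for centered $C$.

### (2.5) Sparsification and Chebyshev polynomials

As in [Ba14], we use the theorem of Batson, Spielman and Srivastava [BSS12] with parameter $4$. We state it for spaces of functions.

**(2.5.1) Theorem.** *Let $\nu$ be a finitely supported positive measure, and let $\mathcal F$ be a $D$-dimensional space of real functions. There is a positive measure $\nu'$, supported on at most $4D$ points of the support of $\nu$, such that*
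$$\int f^2d\nu\le\int f^2d\nu'\le9\int f^2d\nu\quad\text{for all }f\in\mathcal F.$$

The Chebyshev polynomial $T_m$ of degree $m\ge1$ satisfies $|T_m|\le1$ on $[-1,1]$. On $[1,\infty)$ it is strictly increasing, and
$$2T_m(t)=\left(t-\sqrt{t^2-1}\right)^m+\left(t+\sqrt{t^2-1}\right)^m.$$

## 3. Proofs

The main step toward Theorem 1.1 is a packing bound for Lipschitz graphs. Its proof draws on two known ideas. The use of Gaussian smoothing to find a scale of affine approximation comes from quantitative differentiation, see Hytönen and Naor [HN19]. The comparison of the pseudo-Euclidean volume of a graph with the volumes of its two projections appears in the work of Kim, McCann and Warren [KMW10].

**(3.1) Lemma.** *For any $\eta,\kappa\in(0,1)$ there is $\delta_0=\delta_0(\eta,\kappa)>0$ such that the following holds for all $d$ and all $0<\delta\le\delta_0$. Let $f:\mathbb R^d\to\mathbb R^d$ be $(1-\kappa)$-Lipschitz, and let $\Lambda\subset\mathbb R^d$ be a finite set with*
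$$\|u-u'\|^2-\|f(u)-f(u')\|^2\ge\delta^2\quad\text{for distinct }u,u'\in\Lambda.\tag{3.1.1}$$
*Let $K_+$ and $K_-$ be convex bodies, each containing a ball of radius $\kappa$, such that $u\pm f(u)\in K_\pm$ for all $u\in\Lambda$. Then*
$$|\Lambda|\le e^2d\,e^{\eta d}\,\Delta_d\,(2/\delta)^d\,V,\qquad\text{where}\quad V=\sqrt{\operatorname{vol}K_+\operatorname{vol}K_-}.$$

*Proof.* Put $L=16/(\kappa\eta)$ and $M=5+\ln(1/\kappa)$. Choose a positive integer $n$ with
$$M+1+2L\sqrt{2Mn}\le n/L^2,\tag{3.1.2}$$
and let $\delta_0=\eta\kappa/(6L^n)$. None of these numbers depends on $d$. Since $2^d\Delta_d\ge1$, we may assume that $|\Lambda|\ge V\delta^{-d}$.

Let $\sigma_j=L^j\delta$ for $0\le j\le n$, and let $s_j=(\sigma_j^2-\sigma_{j-1}^2)^{1/2}$ for $j\ge1$. Let $U$ be uniform on $\Lambda$. Using copies $g_0,\dots,g_n$ of $g$, independent of each other and of $U$, define
$$W_0=U+\sigma_0g_0,\qquad W_j=W_{j-1}+s_jg_j.$$
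Then $W_j-U$ is independent of $U$ and has the law of $\sigma_jg$. Computing the mutual information of $U$ and $W_j$ in two ways and using (2.3.1), we get
$$\ln|\Lambda|=h(W_j)-h(\sigma_jg)+H(U\mid W_j)\le h(W_j)-d\ln\sigma_j+H(U\mid W_j).\tag{3.1.3}$$

Define
$$f_j(w)=\mathbf Ef(w+\sigma_jg),\qquad J_j(w)=Df_j(w),\qquad G_j(w)=I-J_j(w)^*J_j(w).$$
The map $f_j$ is smooth and $(1-\kappa)$-Lipschitz, and $\|f_j-f\|\le\sigma_j$ everywhere. In particular, $G_j\succeq\kappa I$.

*Step 1. An upper bound for $h(W_j)$.* The maps $F_\pm(w)=w\pm f_j(w)$ are bi-Lipschitz diffeomorphisms of $\mathbb R^d$. Comparing $F_\pm(W_j)$ with $U\pm f(U)$, we find
$$\mathbf E\operatorname{dist}\bigl(F_\pm(W_j),K_\pm\bigr)\le2\,\mathbf E\|W_j-U\|+\sigma_j\le3\sigma_j\le\eta\kappa/2.$$
The change of variables formula and Part 1 of Lemma 2.2.1 give
$$h(W_j)+\mathbf E\ln\det\bigl(I\pm J_j(W_j)\bigr)=h\bigl(F_\pm(W_j)\bigr)\le\ln\operatorname{vol}K_\pm+c_d+\eta d/2.$$
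Adding a skew-symmetric matrix to a positive definite one does not decrease the determinant. Hence
$$\det(I+J_j)\det(I-J_j)=\det\bigl((I+J_j^*)(I-J_j)\bigr)=\det(G_j+J_j^*-J_j)\ge\det G_j.$$
Averaging over the two signs, we obtain for every $j$
$$h(W_j)+\tfrac12\mathbf E\ln\det G_j(W_j)\le\ln V+c_d+\eta d/2.\tag{3.1.4}$$

*Step 2. The total growth of entropy.* By (3.1.4),
$$h(W_n)\le\ln V+d\bigl(2+\ln(1/\kappa)\bigr).$$
The set $\Lambda$ is $\delta$-separated. Apply Part 2 of Lemma 2.2.1 to the law of $U$ given $W_0=w$, with $G=I$, $\sigma=\delta$, and $1$ in place of $\kappa$. Averaging over $w$ gives $H(U\mid W_0)\le d\ln2+c_d+d\le3d$. By (3.1.3) and the assumption $|\Lambda|\ge V\delta^{-d}$, we have $h(W_0)\ge\ln V-3d$. Therefore the non-negative numbers $\alpha_j=\bigl(h(W_j)-h(W_{j-1})\bigr)/d$ satisfy
$$\alpha_1+\dots+\alpha_n\le M.\tag{3.1.5}$$

*Step 3. A scale at which $f$ is nearly affine.* By Gaussian integration by parts, $g\mapsto\sigma_jJ_j(w)g$ is the orthogonal projection in $L^2$ of the map $g\mapsto f(w+\sigma_jg)$ onto the linear maps. Projections do not increase norms, so
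$$\sigma_j\|J_j(w)-J_j(w')\|_2\le\|w-w'\|.$$
As $\|J_j\|_2\le1$, the function $\|J_j(\cdot)\|_2^2$ is $(2/\sigma_j)$-Lipschitz.

For $j\ge1$ we have $f_j(w)=\mathbf Ef_{j-1}(w+s_jg)$ and $J_j(w)=\mathbf EJ_{j-1}(w+s_jg)$. Using the second identity and then Lemma 2.3.3, we get
$$\begin{aligned}\beta_j&:=\mathbf E\|J_{j-1}(W_j+s_jg)-J_j(W_j)\|_2^2\\&=\mathbf E\|J_{j-1}(W_j+s_jg)\|_2^2-\mathbf E\|J_j(W_j)\|_2^2\\&\le\mathbf E\|J_{j-1}(W_{j-1})\|_2^2-\mathbf E\|J_j(W_j)\|_2^2+2L\sqrt{2\alpha_j}.\end{aligned}$$
The differences telescope, so (3.1.5) and the Cauchy–Schwarz inequality give $\sum_j\beta_j\le1+2L\sqrt{2Mn}$. By (3.1.2), some $j\in\{1,\dots,n\}$ has $\alpha_j+\beta_j\le L^{-2}$. We fix this $j$ and put
$$a_w(y)=f_j(w)+J_j(w)(y-w),\qquad\psi(y,w)=\|f_{j-1}(y)-a_w(y)\|.$$

For each $w$, the map $g\mapsto f_{j-1}(w+s_jg)-a_w(w+s_jg)$ has mean zero. By (2.3.2),
$$\mathbf E\,\psi(W_j+s_jg,W_j)\le s_j\sqrt{\beta_j}\le\sigma_j/L.$$
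The function $\psi$ is $2$-Lipschitz in $y$, so Lemma 2.3.3 gives
$$\mathbf E\,\psi(W_{j-1},W_j)\le(1+2\sqrt2)\sigma_j/L\le4\sigma_j/L.$$
Replacing $W_{j-1}$ by $U$ costs at most $2\sigma_{j-1}$. Replacing $f_{j-1}$ by $f$ costs at most $\sigma_{j-1}=\sigma_j/L$. Hence
$$\mathbf E\|f(U)-a_{W_j}(U)\|\le7\sigma_j/L.\tag{3.1.6}$$

*Step 4. An upper bound for $H(U\mid W_j)$.* Fix $w$, write $J=J_j(w)$ and $G=G_j(w)$, and define
$$\pi_w(u)=u-G^{-1}J^*\bigl(f(u)-a_w(u)\bigr).$$
For distinct $u,u'\in\Lambda$, put $\xi=u-u'$ and $\zeta=f(u)-f(u')$. Then
$$y:=\pi_w(u)-\pi_w(u')=G^{-1}(\xi-J^*\zeta).$$
With $b=\zeta-Jy$ we have $\xi=y+J^*b$ and $\zeta=Jy+b$. By (3.1.1),
$$\delta^2\le\|\xi\|^2-\|\zeta\|^2=\langle Gy,y\rangle+\|J^*b\|^2-\|b\|^2\le\langle Gy,y\rangle.$$
Thus $\pi_w$ is injective on $\Lambda$, and Part 2 of Lemma 2.2.1 applies to the law of $\pi_w(U)$ given $W_j=w$. We use it with $\sigma=\sigma_j$.

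The operator norm of $G^{-1}J^*$ is at most $1/\kappa$, so (3.1.6) gives
$$\mathbf E\|\pi_{W_j}(U)-W_j\|\le\sigma_j+7\sigma_j/(\kappa L).$$
Also $\delta/\sqrt\kappa\le\sigma_j/(\kappa L)$, because $j\ge1$. Since $8/(\kappa L)=\eta/2$, averaging over $w$ yields
$$H(U\mid W_j)\le\ln\bigl(\Delta_d(2\sigma_j/\delta)^d\bigr)+\tfrac12\mathbf E\ln\det G_j(W_j)+c_d+\eta d/2.$$
Substituting this into (3.1.3) and applying (3.1.4), we arrive at
$$\ln|\Lambda|\le\ln\bigl(\Delta_d(2/\delta)^dV\bigr)+2c_d+\eta d.$$
It remains to recall that $e^{2c_d}\le e^2d$. ∎

### (3.2) Proof of Theorem 1.1, Part 1

Choose $0<\eta<1/2$ with $e^{7\eta}\sqrt2<\gamma$. The number $v(C,\tau)$ is invariant under invertible linear maps. So we may assume that the four covering numbers in Theorem 2.4.1 are at most $e^{\eta d}$, for some $R=R(\eta)\ge1$. Put $\kappa=\eta/(2R^2)$, let $\delta_0=\delta_0(\eta,\kappa)$ be given by Lemma 3.1, and define
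$$K_+=C+\kappa(C^\circ+B),\qquad K_-=C^\circ+\kappa(C+B).$$
Both bodies contain $\kappa B$.

The set $C^\circ+B$ is covered by at most $e^{\eta d}$ translates of $2RB$, and hence by at most $e^{2\eta d}$ translates of $2R^2C$. So $K_+$ is covered by at most $e^{2\eta d}$ translates of $(1+\eta)C$, and $\operatorname{vol}K_+\le e^{3\eta d}\operatorname{vol}C$. Likewise $\operatorname{vol}K_-\le e^{3\eta d}\operatorname{vol}C^\circ$. By the Blaschke–Santaló inequality,
$$\sqrt{\operatorname{vol}K_+\operatorname{vol}K_-}\le e^{3\eta d}.\tag{3.2.1}$$

*Step 1. Codes of contact pairs.* Call $z=(x,p)\in C\times C^\circ$ a *contact pair* if $\langle x,p\rangle=1$. For contact pairs $(x,p)$, $(x',p')$ and numbers $s,t>0$ we have
$$\langle tx-sx',\,tp-sp'\rangle=(t-s)^2+ts\bigl(1-\langle x',p\rangle\bigr)+ts\bigl(1-\langle x,p'\rangle\bigr),\tag{3.2.2}$$
and all three terms are non-negative. We parametrize pairs by $(x+p)/2$. This is Minty's device [Mi62], and it is close to the use of a point plus its normal in [Du74], [BI75] and [NNR20].

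Consider the quadratic form
$$q(x,p)=\left\|\frac{x+p}2\right\|^2-(1-\kappa)^2\left\|\frac{x-p}2\right\|^2$$
on $\mathbb R^d\times\mathbb R^d$. Whenever $\langle x,p\rangle\ge0$, we have $\|x-p\|\le\|x+p\|$ and
$$q(x,p)\ge\langle x,p\rangle,\qquad q(x,p)\ge\frac\kappa4\bigl(\|x\|^2+\|p\|^2\bigr).\tag{3.2.3}$$
A *$\delta$-code* is a set $S$ of contact pairs with $q(z-z')\ge\delta^2$ for distinct $z,z'\in S$. We claim that for $0<\delta\le\delta_0$ every $\delta$-code satisfies
$$|S|\le m(\delta):=\frac{2e^2d}\eta\,e^{6\eta d}\,\Delta_d\left(\frac2\delta\right)^{d-1}.\tag{3.2.4}$$

It suffices to treat finite $S$. Consider the pairs $tz$, where $z\in S$ and $t\in\{1,1-\delta,1-2\delta,\dots\}\cap[1-\eta,1]$. There are at least $\eta/\delta$ values of $t$. If $(t,z)\ne(s,z')$, then
$$q(tz-sz')\ge(1-\eta)^2\delta^2.$$
For $t=s$ this follows by homogeneity, and for $t\ne s$ it follows from (3.2.2) and (3.2.3). In particular, the points $u=t(x+p)/2$ are all distinct. Let $\Lambda$ be the set of these points, and put
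$$f(u)=(1-\kappa)\,t(x-p)/2.$$
By (3.2.2), $f$ is $(1-\kappa)$-Lipschitz on $\Lambda$. By Kirszbraun's theorem it extends to $\mathbb R^d$ with the same constant. Moreover,
$$u+f(u)=t\left(1-\tfrac\kappa2\right)x+t\tfrac\kappa2\,p\in K_+,\qquad u-f(u)=t\left(1-\tfrac\kappa2\right)p+t\tfrac\kappa2\,x\in K_-.$$
Lemma 3.1, with $(1-\eta)\delta$ in place of $\delta$, and (3.2.1) give
$$\frac\eta\delta\,|S|\le e^2d\,e^{4\eta d}\,\Delta_d\left(\frac2{(1-\eta)\delta}\right)^d.$$
Since $(1-\eta)^{-1}\le e^{2\eta}$, this proves (3.2.4).

*Step 2. Choosing the vertices.* Let $0<\epsilon<\epsilon_0=\min\{\eta,\delta_0^2/2\}$, and put
$$\delta=\sqrt{\frac{2\epsilon}{(1+\eta)(1+\epsilon)}}\le\delta_0,\qquad\theta=\frac{\eta\kappa}{10},\qquad m=m(\delta).$$
A single contact pair is a code, so $m\ge1$. Let $S$ be a $\theta\delta$-code that is maximal under inclusion. By (3.2.4), $|S|\le\theta^{-(d-1)}m$.

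Say that $z'=(x',p')$ *serves* $z=(x,p)$ if
$$q(z-z')<\delta^2\qquad\text{and}\qquad1-\langle x',p\rangle\le\delta^2/2.$$
Every contact pair serves itself. If $q(z-z')<\delta^2$, then by (3.2.2) and (3.2.3) at least one of $z,z'$ serves the other. We now pass from independence to domination in a directed graph, cf. [H+18].

Let $S'\subset S$ be non-empty, and join distinct $z,z'\in S'$ by an edge if $q(z-z')<\delta^2$. Independent sets of this graph are $\delta$-codes, so they have at most $m$ elements. By Turán's theorem, at least $|S'|^2/m$ elements $(z,z')$ of $S'\times S'$, the diagonal included, satisfy $q(z-z')<\delta^2$. Hence some element of $S'$ serves at least $|S'|/(2m)$ elements of $S'$.

Starting with $S'=S$, we select such an element, remove everything it serves, and repeat. After at most $\lceil2m(d-1)\ln(1/\theta)\rceil$ rounds, no more than $\theta^{d-1}|S|\le m$ elements remain, and we select those too. We obtain a set $S_0\subset S$ such that each element of $S$ is served by an element of $S_0$, and
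$$|S_0|\le2md\ln(1/\theta).\tag{3.2.5}$$
Let $P=\operatorname{conv}\{x:(x,p)\in S_0\}$. Then $P\subset C$.

*Step 3. The accuracy of approximation.* Let $p$ be any vector with $\max_{x\in C}\langle x,p\rangle=1$, and complete it to a contact pair $z=(x,p)$. By maximality, there is $z_1=(x_1,p_1)\in S$ with $q(z-z_1)<\theta^2\delta^2$. Let $z_2=(x_2,p_2)\in S_0$ serve $z_1$. By (3.2.2) and (3.2.3),
$$1-\langle x_1,p\rangle\le\theta^2\delta^2,\qquad\|p-p_1\|\le\frac{2\theta\delta}{\sqrt\kappa},\qquad\|x_1-x_2\|\le\frac{2\delta}{\sqrt\kappa}.$$
Consequently,
$$\begin{aligned}1-\langle x_2,p\rangle&=\bigl(1-\langle x_1,p\rangle\bigr)+\langle x_1-x_2,\,p-p_1\rangle+\bigl(1-\langle x_2,p_1\rangle\bigr)\\&\le\left(\theta^2+\frac{4\theta}\kappa+\frac12\right)\delta^2\le\frac{1+\eta}2\,\delta^2=\frac\epsilon{1+\epsilon}.\end{aligned}$$
So $\max_{y\in P}\langle y,p\rangle\ge1/(1+\epsilon)$ for every such $p$, which means that $C\subset(1+\epsilon)P$.

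Finally, $2/\delta\le e^\eta\sqrt{2/\epsilon}$. By (3.2.4) and (3.2.5), the number of vertices of $P$ is at most
$$A'\,d^2\,\Delta_d\left(\frac{e^{7\eta}\sqrt2}{\sqrt\epsilon}\right)^{d-1},$$
where $A'$ depends only on $\eta$. Since $e^{7\eta}\sqrt2<\gamma$, this is at most $A\Delta_d(\gamma/\sqrt\epsilon)^{d-1}$ for a suitable $A=A(\gamma)$. ∎

### (3.3) Proof of Theorem 1.1, Part 2

We use the classical lifting of a packing to a spherical code. Define $\delta,\rho>0$ by $\delta^2=2\epsilon(1+1/d)$ and $\rho^2=1-\delta^2/4$; note that $\delta^2<2$. Consider the cylinder
$$Z=\bigl\{(y,t)\in\mathbb R^{d-1}\times\mathbb R:\ \|y\|\le\rho,\ 0\le t\le\delta/\sqrt d\bigr\}.$$
Since $B$ lies in a cylinder of radius $1$ and height $2$, we have $\operatorname{vol}Z\ge\rho^{d-1}\delta/(2\sqrt d)$.

Let $\{(y_i,t_i):1\le i\le N\}$ be a largest $\delta\sqrt{1+1/d}$-separated subset of $Z$. Averaging over translates of periodic packings with density approaching $\Delta_d$, we get
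$$N\ge\Delta_d\left(\frac2{\delta\sqrt{1+1/d}}\right)^d\operatorname{vol}Z\ge\frac{\Delta_d}{\sqrt{ed}}\left(\frac4{\delta^2}-1\right)^{(d-1)/2}\ge\frac{\Delta_d}{e\sqrt d}\left(\frac2\epsilon-2\right)^{(d-1)/2}.$$

The points $y_i$ are $\delta$-separated. The unit vectors $x_i=\bigl(y_i,\sqrt{1-\|y_i\|^2}\bigr)$ have last coordinate at least $\delta/2$. So for $i\ne j$ we have $\|x_i\pm x_j\|\ge\delta$, that is, $|\langle x_i,x_j\rangle|\le s$, where $s=1-\delta^2/2>0$. Let
$$C=\operatorname{conv}\bigl(\{\pm x_1,\dots,\pm x_N\}\cup sB\bigr).$$

Suppose that $P\subset C\subset(1+\epsilon)P$. Write each vertex $w$ of $P$ as a convex combination of the points $\pm x_i$ and a point of $sB$, and let $\lambda_i(w)$ be the coefficient of $x_i$. Then
$$\langle w,x_i\rangle\le1-\bigl(1-\lambda_i(w)\bigr)\delta^2/2.$$
For each $i$, some vertex $w$ has $\langle w,x_i\rangle\ge1/(1+\epsilon)\ge1-\epsilon$, which forces $\lambda_i(w)\ge1/(d+1)$. A single vertex can do this for at most $d+1$ indices $i$. Hence $P$ has at least $N/(d+1)$ vertices. ∎

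We turn to Theorem 1.3. Let $\mathcal P_i$ be the space of real polynomials of degree at most $i$ on $\mathbb R^d$, and let $D_i=\dim\mathcal P_i=\binom{d+i}d$.

**(3.4) Lemma.** *Let $C\subset\mathbb R^d$ be a non-empty compact set and let $1\le m\le k$. There is a set $X\subset C$ with $|X|\le4D_k$ such that*
$$\max_C|f|\le3\sqrt{D_k/D_{k-m}}\ \max_X|f|\quad\text{for all }f\in\mathcal P_m.$$

*Proof.* Put $j=k-m$. It is enough to treat sets $C$ with non-empty interior, and to prove the bound with $D_k/D_j$ replaced by an arbitrary larger number $\theta$. Indeed, we can then apply the result to $C+B/n$ with $\theta_n\downarrow D_k/D_j$ and pass to a convergent subsequence of $4D_k$-tuples of points. After scaling, we may also assume that $C\subset[-1,1]^d$.

Consider the finitely supported positive measures $\nu$ on $C$ for which $\int f^2d\nu>0$ for all non-zero $f\in\mathcal P_k$. For $i\le k$, let $\Gamma_i(\nu)$ be the Gram determinant in $L^2(\nu)$ of the monomials of degree at most $i$. Define
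$$\Phi(\nu)=\frac{\ln\Gamma_k(\nu)}{D_k}-\frac{\ln\Gamma_j(\nu)}{D_j}.$$
For $j=0$ this is the optimal design functional of Kiefer and Wolfowitz [KW60], whose maximization is dual to the minimum volume ellipsoid problem used in [Ba14].

We first show that $\Phi\le0$. Order the monomials by degree and then lexicographically. Let $b(\alpha)>0$ be the squared distance in $L^2(\nu)$ from $x^\alpha$ to the span of the preceding monomials. By Gram–Schmidt orthogonalization, $D_i^{-1}\ln\Gamma_i$ is the average of $\ln b(\alpha)$ over $|\alpha|\le i$. Multiplication by a coordinate $x_r$ preserves the order and does not increase the norm. Hence $b(\alpha+e_r)\le b(\alpha)$ for $|\alpha|<k$, where $e_1,\dots,e_d$ is the standard basis.

Let $i<k$. Pick $\alpha$ uniformly with $|\alpha|\le i$, and put $\alpha_0=i-|\alpha|$ and $e_0=0$. For $r=0,\dots,d$, move to $\alpha+e_r$ with probability $(\alpha_r+1)/(i+d+1)$. Given $\beta$ with $|\beta|\le i+1$, put $\beta_0=i+1-|\beta|$. The probability of arriving at $\beta$ is
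$$\frac1{D_i}\sum_{r=0}^d\frac{\beta_r}{i+d+1}=\frac{i+1}{(i+d+1)D_i}=\frac1{D_{i+1}}.$$
Thus the move ends at a uniformly distributed multi-index of degree at most $i+1$, and it never increases $b$. So $D_i^{-1}\ln\Gamma_i$ is non-increasing in $i$, and $\Phi\le0$.

Next, let
$$Q_i(x)=\max\left\{f(x)^2:\ f\in\mathcal P_i,\ \int f^2d\nu=1\right\}>0.$$
By the formula for the determinant of a rank one update, adding a mass $t$ at $x$ multiplies $\Gamma_i(\nu)$ by $1+tQ_i(x)$. Since $\theta>D_k/D_j$, there is a small $s>0$ with
$$\omega:=\frac{\ln(1+s\theta)}{D_k}-\frac{\ln(1+s)}{D_j}>0.$$
Choose $\nu$ with $\Phi(\nu)>\sup\Phi-\omega$. Then
$$Q_k(x)\le\theta\,Q_j(x)\quad\text{for all }x\in C,\tag{3.4.1}$$
since otherwise adding the mass $s/Q_j(x)$ at $x$ would increase $\Phi$ by at least $\omega$.

Apply Theorem 2.5.1 to $\nu$ and $\mathcal P_k$, and let $X$ be the support of $\nu'$. Given $x\in C$, choose $p\in\mathcal P_j$ with $\int p^2d\nu=1$ and $p(x)^2=Q_j(x)$. If $f\in\mathcal P_m$, then $fp\in\mathcal P_k$, so
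$$f(x)^2Q_j(x)\le Q_k(x)\int f^2p^2d\nu\le Q_k(x)\int f^2p^2d\nu'\le9\,Q_k(x)\max_Xf^2.$$
By (3.4.1), $|f(x)|\le3\sqrt\theta\max_X|f|$. ∎

**(3.5) Remark.** We have $D_{2m}/D_m\le2^d$. So Lemma 3.4 with $k=2m$ shows that every compact set in $\mathbb R^d$ has an *optimal polynomial mesh*: a subset of $O_d(m^d)$ points that norms $\mathcal P_m$ up to a constant independent of $m$. For convex bodies this was proved by Dai and Prymak [DP24]; see [PV26] for recent results on other classes of sets.

### (3.6) Proof of Theorem 1.3

With Lemma 3.4 in hand, the argument is Barvinok's [Ba14]. Take $X$ from the lemma and put
$$P=\operatorname{conv}\bigl(X\cup(-1/\mu)X\bigr).$$
This polytope lies in $C$, contains the origin, has at most $8D_k$ vertices, and is symmetric if $\mu=1$.

Let $\ell$ be a linear function with $\ell\le1$ on $P$. Then $-\mu\le\ell\le1$ on $X$, so the polynomial
$$f=T_m\left(\frac{2\ell+\mu-1}{\mu+1}\right)\in\mathcal P_m$$
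satisfies $|f|\le1$ on $X$. By Lemma 3.4 and the hypothesis,
$$f\le3\sqrt{D_k/D_{k-m}}\le T_m(\lambda)\quad\text{on }C.$$
As $T_m$ is strictly increasing on $[1,\infty)$, it follows that $\ell\le\tau$ on $C$. By the separation theorem, $C\subset\tau P$. ∎

### (3.7) Proof of Corollary 1.4

Put $\rho=\sqrt{1+d/k}$ and $m=\lceil\sqrt k\rceil$. Then
$$\frac{D_k}{D_{k-m}}=\prod_{i=k-m+1}^k\frac{d+i}i\le\left(\frac k{k-m+1}\right)^m\rho^{2m}.$$
Choose $k_0$ so that $6^{1/m}\sqrt{k/(k-m+1)}\le\gamma$ for all $k\ge k_0$. This choice does not involve $d$. The number $\tau_0=\frac12\bigl(\gamma\rho+(\gamma\rho)^{-1}\bigr)$ satisfies
$$\left(\tau_0+\sqrt{\tau_0^2-1}\right)^m=(\gamma\rho)^m\ge6\sqrt{D_k/D_{k-m}}.$$
Theorem 1.3 with $\mu=1$ gives $v(C,\tau_0)\le8D_k$. The corollary follows, since
$$\tau_0\le\frac\gamma2\left(\rho+\frac1\rho\right)=\gamma\,\frac{d+2k}{2\sqrt{k(d+k)}}.\qquad∎$$

## References

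[AFM24] S. Arya, G. D. da Fonseca and D. M. Mount, *Economical convex coverings and applications*, SIAM J. Comput. **53** (2024); arXiv:2303.08349.

[Ba14] A. Barvinok, *Thrifty approximations of convex bodies by polytopes*, Int. Math. Res. Not. (2014), no. 16, 4341–4356; arXiv:1206.3993.

[BSS12] J. Batson, D. A. Spielman and N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. **41** (2012), 1704–1721.

[BI75] E. M. Bronshtein and L. D. Ivanov, *The approximation of convex sets by polyhedra*, Siberian Math. J. **16** (1975), 852–853.

[DP24] F. Dai and A. Prymak, *Optimal polynomial meshes exist on any multivariate convex domain*, Found. Comput. Math. **24** (2024), 989–1018.

[Du74] R. M. Dudley, *Metric entropy of some classes of sets with differentiable boundaries*, J. Approx. Theory **10** (1974), 227–236.

[H+18] A. Harutyunyan, T.-N. Le, A. Newman and S. Thomassé, *Domination and fractional domination in digraphs*, Electron. J. Combin. **25** (2018), no. 3.

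[HR26] H. Huang and M. Rudelson, *Hardness of approximation of centered convex bodies by polytopes*, preprint arXiv:2602.23034 (2026).

[HN19] T. Hytönen and A. Naor, *Heat flow and quantitative differentiation*, J. Eur. Math. Soc. **21** (2019), 3415–3466.

[KL78] G. A. Kabatiansky and V. I. Levenshtein, *Bounds for packings on a sphere and in space*, Problems Inform. Transmission **14** (1978), 1–17.

[KW60] J. Kiefer and J. Wolfowitz, *The equivalence of two extremum problems*, Canad. J. Math. **12** (1960), 363–366.

[KMW10] Y.-H. Kim, R. J. McCann and M. Warren, *Pseudo-Riemannian geometry calibrates optimal transportation*, Math. Res. Lett. **17** (2010), 1183–1197.

[Mi26] T. Milo, *Perturbed triangular matrices have high rank: proof and applications*, preprint arXiv:2612.14876 (2026).

[Mi62] G. J. Minty, *Monotone (nonlinear) operators in Hilbert space*, Duke Math. J. **29** (1962), 341–346.

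[NNR20] M. Naszódi, F. Nazarov and D. Ryabogin, *Fine approximation of convex bodies by polytopes*, Amer. J. Math. **142** (2020), 809–820; arXiv:1705.01867.

[PV26] D. Pinasco and M. V. Venuti, *Optimal polynomial meshes beyond geometric boundary regularity via Green sublevels*, preprint arXiv:2608.27618 (2026).

[Pi89] G. Pisier, *The Volume of Convex Bodies and Banach Space Geometry*, Cambridge University Press, 1989.

[Ro63] C. A. Rogers, *Covering a sphere with spheres*, Mathematika **10** (1963), 157–164.

[Ta96] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. **6** (1996), 587–600.

[Vr24] B.-H. Vritsiou, *Regular ellipsoids and a Blaschke–Santaló-type inequality for projections of non-symmetric convex bodies*, J. Funct. Anal. **286** (2024); arXiv:2303.17753.

[Zh11] H. Zhang, *Primitivity and independent sets in direct products of vertex-transitive graphs*, J. Graph Theory **67** (2011), 218–225.
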